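# The geometric Weil representation: equivalence, Ext groups and rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafforgue and Lysenko constructed a functor from the Heisenberg model of the Weil representation of $\widetilde{\mathrm{Sp}}_{2d}(k((t)))$ to perverse sheaves on a gerbe $\mathcal X$ over the space of discrete Lagrangian lattices. They defined the Weil category as its essential image. We refine this functor to an equivalence between the $\{\pm1\}$-equivariant Heisenberg model and a Serre subcategory defined by a local condition on $\mathcal X$. We compute all Ext groups between objects of the image. We show that every nonconstant irreducible perverse sheaf on $\mathcal X$ occurs in a tensor power of the geometric Weil representation. We also answer a question of Genestier and Lysenko in characteristic two.

## 1. Introduction

Let $k$ be algebraically closed, of characteristic $p>2$ except in §7. Put $\mathcal O=k[[t]]$ and $F=k((t))$. Let $M$ be a free $\mathcal O$-module of rank $2d>0$ with a symplectic form valued in $\mathcal O\,dt$. The residue makes $M(F)$ symplectic over $k$.

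Let $\mathcal X=\widetilde{\mathcal L}_d(M(F))$ be the gerbe of square roots of the determinant line bundle on the scheme of discrete Lagrangian lattices. A complex on $\mathcal X$ is *genuine* if $-1\in\mu_2$ acts on it by $-1$. Fix a point $L^0\in\mathcal X(k)$ over a lattice $L$. Let $\mathcal H_L\subset D\mathcal H_L$ be the corresponding abelian and triangulated Heisenberg models. These categories are recalled in §6.

### Known results

The main theorem of Lafforgue and Lysenko [LL, Theorem 2] gives a t-exact functor
$$\mathcal F:D\mathcal H_L\to D(\mathcal X).$$
It says that the essential image $\mathcal W$ of $\mathcal H_L$ is independent of $L^0$ and stable under the metaplectic group. This functor is used for geometric theta lifting in [Ly2, Ly3].

Gurevich and Hadani [GH] construct a finite-dimensional categorical Weil representation, keeping the Heisenberg variable. Fu [Fu] and Mezer [Me] study derived Hecke actions on other models of the local Weil category. Genestier and Lysenko [GL] construct the finite-dimensional analogue of $\mathcal W$ in characteristic two, and leave open whether it is equivalent to their complete Weil category.

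To my knowledge, the literature contains no intrinsic description of $\mathcal W$ and no general computation of its morphisms or Ext groups.

### New results

Let $\Lambda\subset M(F)$ be an open Lagrangian $k$-subspace. The lattices transversal to $\Lambda$ form a *cell* $\mathcal U_\Lambda$, which is a pro-finite-dimensional affine space. The restriction of $A\in D(\mathcal X)$ to $\mathcal U_\Lambda$ is the Fourier transform of a complex on $\mathrm{Sym}^2(M(F)/\Lambda)$. Let $\mathrm{rk}_\Lambda A$ be the largest rank of a tensor in the support of that complex, or $-\infty$ if the complex is zero. Put $\mathrm{rk}\,A=\sup_\Lambda\mathrm{rk}_\Lambda A$.

Let $\sigma$ be the involution $(m,a)\mapsto(-m,a)$ of the Heisenberg group. A superscript $\sigma$ denotes $\sigma$-equivariant objects, and $\mathrm{Ind}\,K=K\oplus\sigma^*K$.

**Theorem A.** *There is a t-exact functor $\mathcal F^{ev}:D\mathcal H_L^\sigma\to D(\mathcal X)$ with $\mathcal F\cong\mathcal F^{ev}\circ\mathrm{Ind}$. It induces an equivalence*
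$$\mathcal H_L^\sigma\ \xrightarrow{\ \sim\ }\ \{A\in P(\mathcal X): A\text{ is genuine and }\mathrm{rk}\,A\le1\}.$$
*The target is a Serre subcategory of $P(\mathcal X)$, and is the closure of $\mathcal W$ under direct summands. The category $\mathcal W$ itself is not abelian.*

Let $\Gamma=\overline{\mathbb Q}_\ell[p_1,p_3,p_5,\dots]$ with $\deg p_i=2i$. It acts on $D(\mathcal X)$ through the power sums of the Chern roots of the tautological bundle.

**Theorem B.** *For all $K,K'\in D\mathcal H_L^\sigma$, cup product gives an isomorphism*
$$\mathrm{Ext}^*(K,K')\otimes\Gamma\ \xrightarrow{\ \sim\ }\ \mathrm{Ext}^*(\mathcal F^{ev}K,\mathcal F^{ev}K').$$
*In particular, for $K,K'\in D\mathcal H_L$,*
$$\mathrm{Ext}^*(\mathcal FK,\mathcal FK')\cong\big(\mathrm{Ext}^*(K,K')\oplus\mathrm{Ext}^*(K,\sigma^*K')\big)\otimes\Gamma .$$
*The Ext algebra of the theta-sheaf $S_{M(F)}$ of [LL, §6.5] is $\Gamma\times\Gamma$.*

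For $r\ge1$, let $\Theta_r$ be the functor $\mathcal F$ for $M^{\oplus r}$, followed by normalized pullback along $R\mapsto R^{\oplus r}$. It realizes the $r$-th tensor power of the Weil representation on $\mathcal X$.

**Theorem C.** *Let $A\in P(\mathcal X)$ be any irreducible object.*

1. *The rank $r=\mathrm{rk}\,A$ is finite, and $A$ is genuine if and only if $r$ is odd.*
2. *If $A|_{\mathcal U_\Lambda}\ne0$, then $\mathrm{rk}_\Lambda A\in\{r-1,r\}$.*
3. *If $r=0$, then $A$ is constant. If $r\ge1$, then $A$ is a subquotient of a perverse cohomology sheaf of some $\Theta_r(K)$.*

**Theorem D.** *In characteristic two, the natural functor of [GL] from the complete Weil category to the non-ramified Weil category is an equivalence.*

Finite-dimensional versions of Theorems A, B and C are Propositions 3, 4 and 8.

The notion of rank, the parity law and the link with orthogonal groups are modelled on the work of Howe [Ho] and Li [Li] on unitary representations. Formula (1) below is not new; see [Ly1] and [GL, Lemma 21]. Lemma 5 is a sheaf version of the classical Wigner transform.

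## 2. The finite-dimensional setting

We write $D(Y)$ for bounded constructible $\overline{\mathbb Q}_\ell$-complexes and $P(Y)$ for perverse sheaves. Tate twists are ignored, and $\mathrm{Ext}^i(A,B)=\mathrm{Hom}_D(A,B[i])$. For a function $f$, the symbol $\psi(f)$ denotes the pullback of the Artin–Schreier sheaf. We use the standard properties of perverse sheaves [BBD] and of the Fourier transform [La, §1].

A complex is *simple* if it is a shift of an irreducible perverse sheaf. The *constituents* of a complex are the irreducible subquotients of its perverse cohomology. Two simple complexes with isomorphic nonzero restrictions to an open substack are isomorphic.

### Cells

Let $(W,\omega)$ be symplectic of dimension $2n\ge2$. Let $X$ be the gerbe of square roots of $R\mapsto\det R$ over its Lagrangian Grassmannian. Put $\Delta=\dim X=n(n+1)/2$. A complex has *parity* $\varepsilon\in\{0,1\}$ if $-1\in\mu_2$ acts on it by $(-1)^\varepsilon$.

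For a Lagrangian $N$, the *cell* $U_N$ consists of the Lagrangians $R$ transversal to $N$. The isomorphisms $R\cong W/N$ trivialize the gerbe over $U_N$. We use this to identify complexes of a fixed parity on that open substack with complexes on $U_N$.

Choose a Lagrangian complement $V$ to $N$. Then $U_N$ consists of the graphs $R_b$ of the maps $b:V\to N$ for which $\omega(v,bv')$ is symmetric. It is dual to $\mathrm{Sym}^2V$ through $\langle b,v^2\rangle=\frac12\omega(v,bv)$.

Write $A|_{U_N}=\mathrm{Four}(\hat A)$, and let $\mathrm{rk}_NA$ be the largest rank on the support of $\hat A$. Changing $V$ translates $U_N$, so it does not change this number. Put $\mathrm{rk}\,A=\max_N\mathrm{rk}_NA$.

Any finite set of Lagrangians $R_i$ lies in one cell: take $N$ in the dense open set $\bigcap U_{R_i}$.

**Lemma 1.** *Let $Z$ be a variety and $0\ne B\in D(X\times Z)$. If $B|_{U_N\times Z}$ is simple or zero for every $N$, then $B$ is simple.*

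*Proof.* If $B$ had two constituents, counted with multiplicity, then some $U_N\times Z$ would meet both supports. ∎

### Input from [LL]

Let $\mathrm{Heis}=W\times\mathbb A^1$ be the Heisenberg group. The model $D\mathcal H_N$ consists of the complexes on $\mathrm{Heis}$ that are left equivariant under $N\times\mathbb A^1$ against $\psi(a)$. Shifted restriction to $V\times\{0\}$ identifies it with $D(V)$, and $\sigma$ becomes $v\mapsto-v$.

In these coordinates, [LL, Theorem 1 and §§3.2–3.6] give the following.

**(I1)** The finite-dimensional functor $\Phi_N:D(V)\to D(X)$ of [LL] is t-exact. It has the form $K\mapsto \mathrm{pr}_{X!}(\mathcal K_N\otimes\mathrm{pr}_V^*K)$, with a genuine kernel $\mathcal K_N\in D(X\times V)$. On $U_N\times V$ this kernel is $\psi(\langle b,v^2\rangle)[\Delta]$. So, with $\mathrm{sq}(v)=v^2$,
$$\Phi_N(K)|_{U_N}=\mathrm{Four}(\mathrm{sq}_!K).\tag{1}$$

**(I2)** For another pair $(N',V')$ there is a t-exact intertwining equivalence $T:D(V)\to D(V')$. It has a kernel $\tau$, and there is an isomorphism of kernels $\mathcal K_{N'}\circ\tau\cong\mathcal K_N$. If $N\cap N'=0$, then $\tau=\psi(Q)[n]$, where $Q$ is a quadratic form on $V'\times V$ whose mixed term is a perfect pairing. In general $\tau$ is a composite of two such kernels. Since $T$ is a left convolution, it commutes with right translations by $\mathrm{Heis}(k)$.

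### The even part

Put $D^\sigma(V)=D([V/\{\pm1\}])$, with heart $P^\sigma(V)$. Its objects are complexes with an involutive isomorphism $\sigma^*K\cong K$, and its morphisms are the invariant ones.

**Lemma 2.** *The kernel $\mathcal K_N$ is simple.*

*Proof.* By (I2), its restriction to $U_{N'}\times V$ is obtained from a shifted rank one local system on $U_{N'}\times V'$ by partial Fourier transforms and twists by rank one local systems. Apply Lemma 1. ∎

On $U_N\times V$, the kernel is a pullback under $\mathrm{id}\times\mathrm{sq}$, so it is $\sigma$-equivariant. By Lemma 2 this structure extends uniquely to $\mathcal K_N$. Hence $\Phi_N(K)$ carries an involution for each $K\in D^\sigma(V)$. Let $\Phi_N^{ev}(K)$ be its invariant summand. Then
$$\Phi^{ev}_N\circ\mathrm{Ind}\cong\Phi_N,\qquad \Phi_N^{ev}(K)|_{U_N}=\mathrm{Four}(qK),\quad\text{where } qK=(\mathrm{sq}_*K)^\sigma.\tag{2}$$

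Quadratic forms are even, so $\tau$ is equivariant for the diagonal action of $\sigma$. The isomorphism in (I2) then induces an equivariant structure on $\mathcal K_N$. By simplicity it agrees with the chosen one up to sign. Changing the sign of the structure on $\tau$ if necessary, we obtain a t-exact equivalence
$$T:D^\sigma(V)\to D^\sigma(V')\quad\text{with}\quad\Phi_{N'}^{ev}\circ T\cong\Phi_N^{ev}.\tag{3}$$
We may therefore change the model at will. We write $\Phi^{ev}$ for $\Phi^{ev}_N$.

## 3. The equivalence in finite dimension

**Proposition 3.**

(a) *The functor $\Phi^{ev}:P^\sigma(V)\to P(X)$ is fully faithful and preserves irreducibility. Its essential image is closed under subquotients.*

(b) *Let $Y\subset X$ be open and let $B\in P(Y)$ be genuine. Suppose that a cell $U_{N'}\subset Y$ meets the support of every constituent of $B$, and that $\mathrm{rk}_{N'}B\le1$. Then $B\cong\Phi^{ev}(K)|_Y$ for some $K\in P^\sigma(V)$.*

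(c) *If an open $Y\subset X$ contains two distinct cells, then $K\mapsto\Phi^{ev}(K)|_Y$ is fully faithful on $P^\sigma(V)$.*

*In particular, $\Phi^{ev}$ identifies $P^\sigma(V)$ with the genuine perverse sheaves of rank $\le1$ on $X$.*

*Proof.* Let $C\subset\mathrm{Sym}^2V$ be the cone of tensors of rank $\le1$. The map $\mathrm{sq}:V\to C$ is finite, and is a $\{\pm1\}$-torsor away from $0$. So $q:P^\sigma(V)\to P(C)$ is exact. It has the left adjoint $\lambda={}^p\!H^0\mathrm{sq}^*$. The projection formula shows that the unit $\mathrm{id}\to q\lambda$ is an isomorphism.

Let $\delta^+$ and $\delta^-$ be the skyscraper at $0$ with the trivial and the sign action. Then $qK=0$ exactly when $K$ is a sum of copies of $\delta^-$. We need two consequences.

(i) *If $K\not\cong\delta^-$ is irreducible, then so is $qK$.* A nonzero subobject $B\subset qK$ gives a nonzero, hence surjective, map $\lambda B\to K$. Applying $q$ gives $B=qK$.

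(ii) *If $\delta^-$ is not a constituent of $K\oplus K'$, then $\mathrm{Hom}(K,K')=\mathrm{Hom}(qK,qK')$.* The kernel and cokernel of $\lambda qK\to K$ are sums of copies of $\delta^-$. So the cokernel vanishes, and every map $\lambda qK\to K'$ kills the kernel.

For each $N'$, put $\delta^-_{N'}=T^{-1}(\delta^-)$. By (2) and (3), this is the only irreducible object whose image under $\Phi^{ev}$ vanishes on $U_{N'}$.

These objects are pairwise non-isomorphic. Indeed, in the model $N'$ the underlying sheaf on $\mathrm{Heis}$ is a shift of $\psi(a)$ on $N'\times\mathbb A^1$, extended by zero. It is isomorphic to its right translate by $(w,0)$ exactly when $w\in N'$. By (I2), this property does not depend on the model.

(a) Let $K$ be irreducible. By (i), the restriction of $\Phi^{ev}K$ to each cell is irreducible or zero, and it is zero for at most one cell. By Lemma 1, $\Phi^{ev}K$ is irreducible.

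Given arbitrary $K,K'$, choose the model $N$ so that $\delta^-_N$ is not a constituent of $K\oplus K'$. No constituent of $\Phi^{ev}K$ then vanishes on $U_N$. So the second map in
$$\mathrm{Hom}(K,K')\to\mathrm{Hom}(\Phi^{ev}K,\Phi^{ev}K')\to\mathrm{Hom}(qK,qK')$$
is injective. The composite is bijective by (ii), so the first map is bijective.

Finally let $0\ne A\subset\Phi^{ev}K$. An irreducible subobject of $A$ is a constituent of $\Phi^{ev}K$, so it has the form $\Phi^{ev}K_0$. By full faithfulness its inclusion comes from an inclusion $K_0\subset K$. Induction on length, applied to $K/K_0$, shows that $A$ comes from a subobject of $K$. Quotients follow by exactness.

(b) We may take $N'=N$. Write $B|_{U_N}=\mathrm{Four}(B_0)$ with $B_0\in P(C)$. Then $\Phi^{ev}(\lambda B_0)$ extends $B|_{U_N}$. The genuine intermediate extension of $B|_{U_N}$ to $X$ is a subquotient of it, and so lies in the image by (a). The restriction of this intermediate extension to $Y$ is $B$, because no constituent of $B$ vanishes on $U_N$.

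(c) No irreducible object of the image vanishes on two distinct cells. So each $\Phi^{ev}K$ is the intermediate extension of its restriction to $Y$. Intermediate extension is fully faithful, so (c) follows from (a).

The last assertion follows from (2), (3), and (b) with $Y=X$. ∎

## 4. Ext groups in finite dimension

Let $c_i$ be the Chern classes of the tautological bundle, and put $c(u)=\sum c_iu^i$. Borel's presentation is
$$H^*(X)=\overline{\mathbb Q}_\ell[c_1,\dots,c_n]\big/\big(\text{coefficients of }c(u)c(-u)-1\big).\tag{4}$$

For $0\ne w\in W$, let $G_w$ be the variety of Lagrangians containing $w$. It is the Lagrangian Grassmannian of $w^\perp/kw$. By (4), the restriction $H^*(X)\to H^*(G_w)$ is surjective with kernel $I=(c_n)$.

The variety $G_w$ is the transversal zero locus of the section $\omega(w,\cdot)$ of the dual tautological bundle, so its class is $\pm c_n$. The Gysin map $H^*(G_w)\to H^{*+2n}(X)$ is dual to the restriction. It is therefore injective, and by the projection formula its image is $I$.

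Fix a graded complement $H$ to $I$ in $H^*(X)$. Then $H\cong H^*(G_w)$ for every $w\neq0$, and $\dim H=\dim I$.

**Proposition 4.** *For all $K,K'\in D^\sigma(V)$, the map*
$$\alpha:\mathrm{Ext}^*(K,K')\otimes H\to\mathrm{Ext}^*(\Phi^{ev}K,\Phi^{ev}K'),\qquad f\otimes h\mapsto h\cup\Phi^{ev}(f),$$
*is bijective.*

We first treat skyscrapers. For $v\in V$ put
$$A_v=\Phi^{ev}(\mathrm{Ind}\,\delta_v)=\mathcal K_N|_{X\times\{v\}}.$$
For $y\in V$ define the variety
$$Z_y=\{(R,w): R\text{ Lagrangian},\ w\in R\cap(y+N)\}.$$

**Lemma 5.** *Put $y=v+v'$ and $z=(v-v')/2$. There are isomorphisms, compatible with the action of $H^*(X)$,*
$$\mathrm{Ext}^i(A_v,A_{v'})\cong H_c^{2\Delta-i}\big(Z_y,\psi(\omega(z,w))\big)^\vee .$$

*Proof.* A bar denotes the objects constructed with $\psi^{-1}$. We first show that $\mathbb DA_v\cong\bar A_v$.

For $v\ne0$, both sides are genuine and irreducible, and they have the same nonzero restriction to $U_N$. For $v=0$ we have $A_0=\Phi^{ev}\delta^+\oplus\Phi^{ev}\delta^-$. By Proposition 3, the first summand is the genuine intermediate extension of the constant perverse sheaf on $U_N$. The second is the only irreducible genuine perverse sheaf of rank $\le1$ that vanishes on $U_N$. Both descriptions are invariant under $\mathbb D$ and under $\psi\mapsto\psi^{-1}$. This proves the claim.

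Now let $v,v'$ vary, and consider two complexes of parity $0$ on $X\times V\times V$. The first is
$$P=\mathcal K_N(R,v)\otimes\bar{\mathcal K}_N(R,v').$$
It is simple by the proof of Lemma 2, applied in both variables.

For the second, take the constant sheaf on the vector bundle
$$\{(R,y,m): y+m\in R\}\subset X\times V\times N$$
over $X$. Tensor it with $\psi(\omega(z,m))[2\Delta]$ and take the $!$-direct image along $m$. The result $P'$ is a shifted partial Fourier transform of a simple complex, so it is simple.

Over $U_N$, the condition $y+m\in R_b$ means $m=by$, and
$$\omega(z,by)=\langle b,v^2\rangle-\langle b,v'^2\rangle.$$
So $P$ and $P'$ agree over $U_N$, and therefore $P\cong P'$. Restrict this isomorphism to the given $(v,v')$ and use
$$\mathrm{Ext}^i(A_v,A_{v'})=H_c^{-i}(X,A_v\otimes\mathbb DA_{v'})^\vee.$$
The resulting isomorphism comes from an isomorphism of complexes on $X$, so it is $H^*(X)$-linear. ∎

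**Lemma 6.** *Cup product $\mathrm{Hom}(A_v,A_{v'})\otimes H\to\mathrm{Ext}^*(A_v,A_{v'})$ is bijective.*

*Proof.* The map $\{(R,w):0\ne w\in R\}\to W\setminus0$ is smooth and proper with fibres $G_w$. By Leray–Hirsch, the classes in $H$ identify the direct image of the constant sheaf with the constant complex $H$.

*Case $v'\ne\pm v$.* Here $y\neq0$ and $z\ne0$. The cohomology in Lemma 5 is $H\otimes H_c^*(y+N,\psi(\omega(z,w)))$, which vanishes.

*Case $v'=\pm v\ne0$.* Since $A_{-v}\cong A_v$, we may take $v'=v$. Then $z=0$, and $Z_y$ is smooth of dimension $\Delta$. Poincaré duality gives $\mathrm{Ext}^*(A_v,A_v)\cong H^*(Z_y)$, and $H\to H^*(Z_y)$ is bijective.

*Case $v=v'=0$.* Now $E^i:=\mathrm{Ext}^i(A_0,A_0)$ is the Borel–Moore homology of $Z_0$ in degree $2\Delta-i$. The closed subset $\{w=0\}$ of $Z_0$ is the Lagrangian Grassmannian. Its complement $Z^\circ$ fibres over $N\setminus0$ with fibres $G_w$. Both pieces are smooth of dimension $\Delta$. We get an $H^*(X)$-linear exact sequence
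$$H^{i-1}(Z^\circ)\xrightarrow{\partial}H^i(X)\to E^i\to H^i(Z^\circ)\xrightarrow{\partial}H^{i+1}(X).$$

We have $H^*(Z^\circ)=H\otimes H^*(N\setminus0)$. Its even part is $H^*(X)/I$ as a module, by restriction to a fibre. It is killed by $\partial$, since $X$ has no odd cohomology. Its odd part has dimension $\dim H$.

Choose $0\ne w\in N$ and consider the closed subset $G_w\times kw\subset Z_0$. The Borel–Moore boundary map from $G_w\times(kw\setminus0)$ to $G_w\times\{0\}$ is surjective. By naturality, the image of $\partial$ contains the Gysin image $I$. Since $\dim I=\dim H$, the map $\partial$ sends the odd part isomorphically onto $I$.

We obtain an exact sequence of graded $H^*(X)$-modules
$$0\to H^*(X)/I\to E^*\to H^*(X)/I\to0,$$
with both outer terms generated in degree $0$. The five lemma gives $E^0\otimes H\cong E^*$. ∎

*Proof of Proposition 4.* We first show that $\Phi^{ev}$, as a functor to genuine complexes, has both adjoints.

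Let $j$ be the inclusion of the gerbe over a cell. The functor $j^*\Phi^{ev}=\mathrm{Four}\circ q\circ T$ has both adjoints, because $q$ has the adjoints $\mathrm{sq}^*$ and $\mathrm{sq}^!$. So $\mathrm{Hom}(A,\Phi^{ev}(-))$ is corepresentable for $A=j_!B$, and $\mathrm{Hom}(\Phi^{ev}(-),A)$ is representable for $A=j_*B$.

For each of these two properties, the objects $A$ having it form a triangulated subcategory. To see this, complete the unit or counit maps to a morphism of triangles and apply the five lemma. Finitely many cells cover $X$, so each of the two families generates all genuine complexes. Hence both adjoints exist.

The Ext groups between the objects $\mathrm{Ind}\,\delta_v$ lie in degree $0$. By Proposition 3(a) and Lemma 6, $\alpha$ is bijective on each pair $(\mathrm{Ind}\,\delta_v,\mathrm{Ind}\,\delta_{v'})$.

Fix $K'=\mathrm{Ind}\,\delta_{v'}$. The source and target of the degree zero part of $\alpha$ are representable functors of $K$. So $\alpha$ is induced by a morphism in $D^\sigma(V)$. Taking $K=\mathrm{Ind}\,\delta_v[i]$ shows that this morphism is an isomorphism on all costalks, hence an isomorphism. Thus $\alpha$ is bijective for every $K$ and every such $K'$.

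Now fix any $K$. The source and target are corepresentable functors of $K'$, so $\alpha$ is again induced by a morphism. By the previous paragraph, this morphism is an isomorphism on all stalks. ∎

## 5. Rank and parity in finite dimension

**Lemma 7.** *If $0\ne A\in D(X)$ has parity $\varepsilon$ and rank $r<n$, then $\varepsilon\equiv r\pmod2$.*

*Proof.* In this proof, $\int$ denotes $!$-direct image and isomorphisms are up to shift.

Choose $N$ and a tensor $\xi_0$ of rank $r$ at which $\hat A$ has a nonzero stalk. Choose dual bases $e_i$ of $V$ and $f_i$ of $N$. Identify $U_N$ and its dual with symmetric matrices, rescaling the pairing to $\mathrm{tr}(b\xi)$. We can arrange that the upper left $r\times r$ block of $\xi_0$ is the identity.

Put $m=r+1\le n$. Let $S\subset U_N$ be the space of matrices supported in the upper left $m\times m$ block, and let $\pi$ send $\xi$ to that block. For $b_0\in U_N$, the inverse Fourier transform of $A|_{b_0+S}$ is $\pi_!(\hat A\otimes\psi(\mathrm{tr}\,b_0\xi))$.

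As $b_0$ varies, the stalks of this complex at $\pi(\xi_0)$ are the stalks of the Fourier transform of the nonzero complex $\hat A|_{\pi^{-1}\pi(\xi_0)}$. So one of them is nonzero. Replacing $e_i$ by $e_i+b_0e_i$, we may assume that this happens for $b_0=0$.

Put $B=A|_S$. Then $\hat B$ is supported in rank $\le r$ and has a nonzero stalk at $\pi(\xi_0)$. Write points of $S$ and of its dual as
$$\begin{pmatrix}a&y\\y^t&z\end{pmatrix},\qquad\begin{pmatrix}\beta&\eta\\\eta^t&\zeta\end{pmatrix},\qquad y,\eta\in k^r.$$
When $\beta=1$, rank $\le r$ means $\zeta=\eta\cdot\eta$. Hence there is a nonzero $g\in D(\mathbb A^r)$ with
$$\int B(a,y,z)\,\psi(-\mathrm{tr}\,a)\,da\cong\int g(\eta)\,\psi(2y\cdot\eta+z\,\eta\cdot\eta)\,d\eta.\tag{5}$$

Replace $(e_m,f_m)$ by $(f_m,-e_m)$ and keep the other basis vectors. This defines a second cell, a subspace $S'$ in it, and $B'=A|_{S'}$. Since $A$ has rank $\le r$ on this cell too, (5) holds for $B'$ with some $g'\in D(\mathbb A^r)$.

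The spaces $S$ and $S'$ meet in $\{z\ne0\}$, where
$$a'=a-yy^t/z,\qquad y'=y/z,\qquad z'=-1/z.$$
The two trivializations of $\det R$ differ by the factor $z$. So on this overlap $B'\cong B\otimes\chi(z)^{\varepsilon}$, where $\chi$ is the quadratic Kummer sheaf.

Fix $\eta'\in k^r$ and consider the complex on $\mathbb G_m$
$$J=\iint B'(a',y',z')\,\psi(-\mathrm{tr}\,a'-2y'\cdot\eta')\,da'\,dy'.$$
Formula (5) for $B'$ and Fourier inversion give
$$J\cong g'(\eta')\otimes\psi(z'\eta'\cdot\eta').$$

We can also compute $J$ from (5) for $B$, using $y=zy'$ and $-\mathrm{tr}\,a'=-\mathrm{tr}\,a+z\,y'\cdot y'$. With $u=y'+\eta$ this gives
$$J\cong\chi(z)^\varepsilon\otimes\int g(\eta)\psi(2\eta\cdot\eta')\,d\eta\ \otimes\int\psi(z\,u\cdot u-2u\cdot\eta')\,du .$$
Complete the square and use the Gauss sum $\int_{\mathbb A^1}\psi(zx^2)\,dx\cong\chi(z)$. The last factor becomes $\chi(z)^r\otimes\psi(z'\eta'\cdot\eta')$.

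Since $g\neq0$, we can choose $\eta'$ so that the middle factor is nonzero. Comparing the two formulas for $J$ shows that $\chi^{\varepsilon+r}$ is constant on $\mathbb G_m$. So $\varepsilon+r$ is even. ∎

For $r\ge1$, let $X^{(r)}$ be the gerbe attached to $W^{\oplus r}$, and let $\Phi^{(r)}$ be its functor from (I1). Define $\iota:X\to X^{(r)}$ by $(R,\mathcal B)\mapsto(R^{\oplus r},\mathcal B^{\otimes r})$, where $\mathcal B$ is the square root of $\det R$.

**Proposition 8.** *Let $A\in P(X)$ be irreducible of parity $\varepsilon$, with $0\le\rho=\mathrm{rk}_NA<n$. Let $r\in\{\rho,\rho+1\}$ satisfy $r\equiv\varepsilon\pmod 2$. Then $\mathrm{rk}\,A=r$. If $r=0$, then $A$ is constant. Otherwise $A$ is a constituent of some $\iota^*\Phi^{(r)}(K)$.*

*Proof.* If $r=0$, then $A$ has parity $0$ and is constant and nonzero on $U_N$. So it is constant. Assume $r\ge1$.

The complex $\iota^*\Phi^{(r)}(K)$ has parity $r$ modulo $2$. By (1), its restriction to $U_N$ is a shift of $\mathrm{Four}(\mu_!K)$, where
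$$\mu:V^{\oplus r}\to\mathrm{Sym}^2V,\qquad(v_i)\mapsto\textstyle\sum v_i^2.$$
The image of $\mu$ is the set of tensors of rank $\le r$. By (I2), the same description holds on every cell. So all constituents of $\iota^*\Phi^{(r)}(K)$ have rank $\le r$.

Let $Z$ be the support of $\hat A$. It lies in the image of $\mu$. Choose a closed point of the generic fibre of $\mu^{-1}(Z)\to Z$ and spread it out. This gives a locally closed $Z'\subset V^{\oplus r}$ that is finite, flat and surjective over a dense open $Z^\circ\subset Z$.

Let $K$ be the pullback of $\hat A$ to $Z'$, extended by zero. By the trace map, $\hat A|_{Z^\circ}$ is a direct summand of $(\mu_!K)|_{Z^\circ}$. Since $\mu_!K$ is supported on $Z$, the sheaf $\hat A$ is a constituent of $\mu_!K$.

So some constituent of $\iota^*\Phi^{(r)}(K)$ has the same parity as $A$ and the same restriction to $U_N$. It is isomorphic to $A$. Thus $\rho\le\mathrm{rk}\,A\le r$. If $r=\rho+1$, Lemma 7 excludes $\mathrm{rk}\,A=\rho$. ∎

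## 6. The local field

### The categories and the functor

We recall [LL, §§5–6]. For $i\ge1$ let $W_i=t^{-i}M/t^iM$, of dimension $2n_i=4di$, and let $X_i$ be its gerbe. (In [LL] the determinant bundle is also tensored with a constant line. This does not affect §§2–5.)

For $j\ge i$, let $X_{i,j}\subset X_j$ be the open substack of Lagrangians meeting $t^iM/t^jM$ trivially. Thus $X_{i,i}=X_i$. The reduction maps $p:X_{i,j+1}\to X_{i,j}$ are iterated affine space bundles. The shifted pullbacks $p^\dagger=p^*[\dim p]$ are t-exact and fully faithful, and they preserve irreducibility.

The stack $\mathcal X$ is the increasing union of the open substacks $\mathcal X_i=\varprojlim_jX_{i,j}$. By definition,
$$D(\mathcal X_i)=\varinjlim_jD(X_{i,j}),\qquad D(\mathcal X)=\varprojlim_iD(\mathcal X_i),$$
and likewise for perverse sheaves.

If $\Lambda\supset t^iM$, then $\mathcal U_\Lambda$ is the limit of the cells $U_{\Lambda/t^jM}\subset X_{i,j}$, each of which is the preimage of the preceding one. Every cell of every $X_j$ arises from some $\Lambda$. Under Fourier transform, $p^\dagger$ becomes extension by zero along
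$$\mathrm{Sym}^2(t^{-j}M/\Lambda)\subset\mathrm{Sym}^2(t^{-j-1}M/\Lambda).$$
So $\mathrm{rk}_\Lambda$ is well defined and can be computed at a finite level.

Choose $i_0\ge1$ with $L\cap t^{i_0}M=0$, and a Lagrangian complement $\Lambda_0\supset t^{i_0}M$ to $L$. For $i\ge i_0$ put $V_i=\Lambda_0/t^iM$. Then $D\mathcal H_L=\varinjlim D(V_i)$, with transition functors the shifted pullbacks along $\pi:V_{i+1}\to V_i$. These are fully faithful, so $D\mathcal H^\sigma_L=\varinjlim D^\sigma(V_i)$.

Let $\mathcal K_i$ and $\Phi_i$ be the kernel and functor attached to the image of $L^0$ in $X_i$. By [LL, Lemmas 5 and 6], there is an isomorphism up to shift
$$(\mathrm{id}\times\pi)_!\big(\mathcal K_{i+1}|_{X_{i,i+1}\times V_{i+1}}\big)\cong(p\times\mathrm{id})^*\mathcal K_i.\tag{6}$$
For $K$ defined at level $i$, the restriction $\mathcal F(K)|_{\mathcal X_i}$ is represented by $\Phi_i(K)$. These restrictions are glued by (6); see [LL, §6.3].

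The right side of (6) is simple, so (6) respects the $\sigma$-equivariant structures up to sign. Inductively on $i$, change the sign of the structure on $\mathcal K_{i+1}$ when necessary, so that (6) is equivariant. Such a change precomposes $\Phi^{ev}_{i+1}$ with the twist by the sign character, so Propositions 3 and 4 remain valid.

The functors $\Phi^{ev}_i$ now glue to a t-exact functor $\mathcal F^{ev}$. By (2), $\mathcal F^{ev}\circ\mathrm{Ind}\cong\mathcal F$.

### Proof of Theorem A

Each $X_{i,j}$ contains infinitely many cells. By Proposition 3(c),
$$K\mapsto\mathcal F^{ev}(K)|_{\mathcal X_i}\ \text{ is fully faithful on }\mathcal H_L^\sigma\text{ for every }i\ge1.\tag{7}$$
Hence $\mathcal F^{ev}$ is fully faithful on $\mathcal H^\sigma_L$. Its values are genuine and have rank $\le1$, by Proposition 3.

Conversely, let $A\in P(\mathcal X)$ be genuine of rank $\le1$. Fix $i$, and represent $A|_{\mathcal X_i}$ by $B\in P(X_{i,j})$ with $j\ge i_0$. Choose a point in the support of each constituent of $B$. The images of these points in $X_i$ lie in one cell, whose preimage in $X_{i,j}$ is a cell of $X_j$. Proposition 3(b) gives $K_i\in\mathcal H_L^\sigma$ and an isomorphism
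$$u_i:A|_{\mathcal X_i}\cong\mathcal F^{ev}(K_i)|_{\mathcal X_i}.$$

By (7) for $\mathcal X_1$, we can identify $K_i$ with $K_1$ so that $u_i$ restricts to $u_1$. Then $(u_{i+1}|_{\mathcal X_i})\circ u_i^{-1}$ is the identity on $\mathcal X_1$, so by (7) it is the identity. The $u_i$ therefore glue to an isomorphism $A\cong\mathcal F^{ev}(K_1)$. This proves the equivalence.

Restriction to a cell and Fourier transform are exact, so the target is a Serre subcategory. Every equivariant object is a direct summand of the induction of its underlying object. So the target is the closure of $\mathcal W$ under direct summands.

Finally, let $\mathbf 1\in\mathcal H_L$ be represented by the constant perverse sheaf on $V_i$. Then $\mathrm{Ind}\,\mathbf 1=\mathbf 1^+\oplus\mathbf 1^-$, and the sign twist exchanges these two non-isomorphic summands. An induced object is isomorphic to its sign twist. So $\mathcal F^{ev}(\mathbf 1^+)$ is a summand of $\mathcal F(\mathbf 1)$ that does not lie in $\mathcal W$. Thus $\mathcal W$ is not idempotent complete, and hence not abelian. ∎

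### Proof of Theorem B

By definition and by full faithfulness of $p^\dagger$,
$$\mathrm{Ext}^m(\mathcal F^{ev}K,\mathcal F^{ev}K')=\varprojlim_{i\gg0}\mathrm{Ext}^m(\Phi_i^{ev}K,\Phi_i^{ev}K').$$

On $X_{i,i+1}$, the tautological bundle is an extension of a trivial bundle by the pullback of the tautological bundle of $X_i$. So the maps $\Gamma\to H^*(X_i)$ are compatible as $i$ varies.

The relations (4) say exactly that the even power sums vanish. Therefore $\Gamma\to H^*(X_i)/(c_{n_i})$ is bijective in degrees $<2n_i$. In those degrees the complement $H$ of §4 is all of $H^*(X_i)$.

The graded space $\mathrm{Ext}^*(K,K')$ is bounded and independent of $i$. By Proposition 4, for each fixed $m$ the map
$$\big(\mathrm{Ext}^*(K,K')\otimes\Gamma\big)^m\to\mathrm{Ext}^m(\Phi_i^{ev}K,\Phi_i^{ev}K')$$
is bijective for all large $i$. This proves the first formula.

The second formula follows from the first, since $\mathrm{Ind}$ is adjoint to the forgetful functor. For $L$ complementary to $\Lambda_0=M$, we have $S_{M(F)}=\mathcal F(\mathbf 1)$ by definition. The Ext algebra of $\mathbf 1^+\oplus\mathbf 1^-$ is $\overline{\mathbb Q}_\ell\times\overline{\mathbb Q}_\ell$, which gives the last assertion. ∎

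### Proof of Theorem C

The maps $\iota:X_j\to X_j^{(r)}$ commute with reduction. So the functors $\iota^*[\dim X_j-\dim X_j^{(r)}]$ define a functor between the limit categories. This is the normalized pullback in the definition of $\Theta_r$.

Restriction $P(\mathcal X)\to P(\mathcal X_i)$ has a left adjoint $e_i$. At each finite level it is ${}^p\!H^0$ of extension by zero, which commutes with $p^\dagger$. We have $(e_iB)|_{\mathcal X_i}=B$.

Let $A$ be irreducible. A nonzero subobject $B\subset A|_{\mathcal X_i}$ gives a surjection $e_iB\to A$, so $B=A|_{\mathcal X_i}$. Thus each $A|_{\mathcal X_i}$ is irreducible or zero.

Take any $\Lambda\supset t^iM$ with $A|_{\mathcal U_\Lambda}\neq0$, and put $\rho=\mathrm{rk}_\Lambda A$. For large $j$, represent $A|_{\mathcal X_i}$ on $X_{i,j}$, and let $A_j$ be its intermediate extension to $X_j$. Then $A_j$ represents $A|_{\mathcal X_j}$, since both are irreducible and have the same nonzero restriction to $\mathcal X_i$.

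Let $r\in\{\rho,\rho+1\}$ have the parity of $A$. Once $n_j>\rho$, Proposition 8 gives $\mathrm{rk}\,A_j=r$. Every open Lagrangian contains $t^jM$ for large $j$, so $\mathrm{rk}\,A=r$. This proves (1), (2), and the case $r=0$ of (3).

Let $r\ge1$. By Proposition 8 and (I2), there is a perverse cohomology sheaf $C$ of some $\Theta_r(K)$ with subobjects $B_1\subset B_2\subset C|_{\mathcal X_j}$ such that $B_2/B_1\cong A|_{\mathcal X_j}$.

Let $C_a$ be the image of $e_jB_a\to C$, for $a=1,2$. Then $C_2/C_1$ is the quotient of $e_j(A|_{\mathcal X_j})$ by a subobject vanishing on $\mathcal X_j$. The surjection $e_j(A|_{\mathcal X_j})\to A$ kills that subobject. So $A$ is a quotient of $C_2/C_1$. ∎

## 7. Characteristic two

Now let $k$ be algebraically closed of characteristic two. Let $\tilde V$ be a free symplectic module over the Witt vectors $W_2(k)$. Genestier and Lysenko [GL, §§6–7] construct:

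- a $\mathbb Z/4$-gerbe $\hat{\mathcal L}$ over the variety of free Lagrangian submodules of $\tilde V$;
- a sheaf $\mathsf F$ of intertwining kernels on $\hat{\mathcal L}\times\hat{\mathcal L}\times\mathrm{Heis}$, with unit and convolution isomorphisms;
- exact functors $\mathcal F_{\hat N}:\mathcal H_{\tilde N}\to P(\hat{\mathcal L})$, compatible with the intertwining equivalences. The object $\mathcal F_{\hat N}K$ is the shifted restriction of $\mathsf F(\cdot,\hat N)*K$ to the unit of $\mathrm{Heis}$.

Their non-ramified Weil category $W(\hat{\mathcal L})$ is the essential image of $\mathcal F_{\hat N}$. Their complete Weil category $W(\tilde V)$ consists of equivariant perverse sheaves $A$ on $\hat{\mathcal L}\times\mathrm{Heis}$, with an isomorphism $\mathsf F*\mathrm{pr}_{23}^*A\cong\mathrm{pr}_{13}^*A$ compatible with unit and convolution. Restriction to the unit of $\mathrm{Heis}$ gives the natural functor $W(\tilde V)\to W(\hat{\mathcal L})$. In [GL, §3.2], and again after Definition 10, they leave open whether it is an equivalence.

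We use the following description from [GL, §4.1 and proof of Lemma 21]. Put $N=\tilde N\otimes k$ and identify $\mathcal H_{\tilde N}$ with $P(N^*)$. On the cell of Lagrangians transversal to $\tilde N$, the functor $\mathcal F_{\hat N}$ is $K\mapsto\mathrm{Four}(\bar\pi_!K)$. Here $\mathrm{Four}$ is an equivalence, and the squaring map $\bar\pi$ is a Frobenius morphism followed by a closed immersion.

*Proof of Theorem D.* The functor $\bar\pi_!$ is fully faithful. By compatibility with the intertwiners, $\mathcal F_{\hat N}$ followed by restriction to any cell is therefore fully faithful.

Transversality can be checked modulo $2$, so any finite set of points still lies in a cell. Given $K,K'$, choose a cell $U$ meeting the support of every constituent of $\mathcal F_{\hat N}K$. In
$$\mathrm{Hom}(K,K')\to\mathrm{Hom}(\mathcal F_{\hat N}K,\mathcal F_{\hat N}K')\to\mathrm{Hom}(\mathcal F_{\hat N}K|_U,\mathcal F_{\hat N}K'|_U),$$
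the composite is bijective and the second map is injective. So $\mathcal F_{\hat N}:\mathcal H_{\tilde N}\to W(\hat{\mathcal L})$ is an equivalence.

It remains to identify $W(\tilde V)$ with $\mathcal H_{\tilde N}$. The suitably shifted functor $K\mapsto\mathsf F(\cdot,\hat N)*K$ is t-exact and conservative. Indeed, over each cell it is an intertwiner, followed by smooth pullback and a relative Fourier transform with rank one twists. The convolution isomorphism makes it a functor $\mathcal H_{\tilde N}\to W(\tilde V)$.

Its inverse is shifted restriction to the fibre over $\hat N$. One composite is the identity by the unit isomorphism. For the other, the structure isomorphism of $A\in W(\tilde V)$ gives $A\cong\mathsf F(\cdot,\hat N)*A_{\hat N}$. This shows that the shifted fibre $A_{\hat N}$ is perverse. Compatibility with convolution makes it an isomorphism in $W(\tilde V)$.

Under this equivalence, the natural functor $W(\tilde V)\to W(\hat{\mathcal L})$ becomes $\mathcal F_{\hat N}$. ∎
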